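\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\affg}{\widehat{\mathfrak{g}}}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\D}{\Delta}
\newcommand{\mbo}{\mathbb{O}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\sT}{\mathsf{T}}
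\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\prin}{Pr}

\title{Complete Reducibility for Admissible $\W$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the rationality theorem for exceptional $\W$-algebras to all nonzero Hamiltonian reductions of admissible affine vertex algebras. First, we prove that Zhu's functor is an equivalence from the positive energy modules of such a $\W$-algebra, twisted or not, to the modules of its Zhu algebra, and we compute that algebra. Second, we deduce that grading restricted modules are completely reducible, and we parametrise the finitely many irreducible ones. Third, we deduce that the reduction is a simple vertex algebra. This proves a conjecture of Kac, Roan and Wakimoto at admissible level for every nilpotent element.
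\end{abstract}

\maketitle

\section{Introduction}

Fix a complex simple Lie algebra $\g$, a nilpotent element $f\in\g$ and a level $k\neq -h^\vee$. Quantum Hamiltonian reduction \cite{FF,KRW} is a functor $H^0_f$ which takes the universal affine vertex algebra $V^k(\g)$ to the affine $\W$-algebra $\W^k(\g,f)$. We write $V_k(\g)$ and $\W_k(\g,f)$ for the simple quotients.

Suppose that $k=-h^\vee+p/q$ is admissible. Arakawa \cite{A15a} attached to $q$ a nilpotent orbit $\mbo_q$, and proved that $H^0_f(V_k(\g))\ne0$ exactly when $f\in\ov{\mbo}_q$. In this case we call $\W_k(\g,f)$ an \emph{admissible} $\W$-algebra. The associated variety of $H^0_f(V_k(\g))$ is the intersection of $\ov\mbo_q$ with the Slodowy slice at $f$. It is a point when $f$ lies in the open orbit $\mbo_q$, and the resulting lisse $\W$-algebras are called \emph{exceptional}.

The representation theory of the exceptional case is semisimple. Rationality was proved for principal $f$ in \cite{A15b}. Arakawa and van Ekeren \cite{AvE} showed that the Ramond twisted Zhu algebra is always semisimple, and proved rationality when $f$ has a good even grading satisfying an integrability condition. McRae \cite{Mc} then proved rationality of all exceptional $\W$-algebras, using tensor categories and modular invariance for lisse vertex algebras.

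For $f$ in the boundary of $\mbo_q$ these methods are not available, and less is known. The case $f=0$ is Arakawa's theorem that $V_k(\g)$ is rational in category $\mathcal O$ \cite{A16}. The analogue for the Bershadsky--Polyakov algebras is in \cite{FKR}. In their recent work on modular invariance, Arakawa, van Ekeren and Li \cite{AvEL} established a semisimplicity property, called stable rationality, for admissible $\W$-algebras with $f$ of standard Levi type. In this paper we treat every $f\in\ov\mbo_q$.

We complete $f$ to an $\mathfrak{sl}_2$-triple $\{e,2x_0,f\}$ and use the conformal structure of the Dynkin grading. Let $\sigma$ be an inner automorphism of $\g$ which fixes the triple and is diagonalisable with eigenvalues of modulus $1$. We call such $\sigma$ a \emph{twist}. It determines a class of twisted modules, which we call $\sigma$-modules (Section \ref{sec:tw}). The choice $\sigma=\exp(2\pi i\ad x_0)$ gives the untwisted modules, and $\sigma=1$ gives the Ramond twisted ones. A module is \emph{grading restricted} if it is the direct sum of finite dimensional generalised $L_0$-eigenspaces and the real parts of the eigenvalues are bounded below.

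Put $\fl=\g^\sigma$, let $L$ be its adjoint group, and let $U(\fl,f)$ be the finite $W$-algebra. Each weight $\la$ in the finite set $\prin^k$ of principal or coprincipal admissible weights determines a maximal ideal $J_\la\subset U(\fl)$ (Section \ref{sec:link}). We write $[\prin^k]_\sigma$ for the quotient of $\prin^k$ by the relation $J_\la=J_\mu$. We write $\Fin_{J}$ for the set of classes of finite dimensional simple $U(\fl,f)$-modules whose image under Skryabin's equivalence has annihilator $J$.

\begin{mainthm}[Theorem \ref{thm:cr}]\label{main1}
Let $k$ be admissible with denominator $q$, let $f\in\ov\mbo_q$, and let $\sigma$ be a twist.
\begin{enumerate}
\item Every grading restricted $\sigma$-module of $\W_k(\g,f)$ is completely reducible.
\item The irreducible ones are finite in number. They are parametrised by the disjoint union of the sets $\Fin_{J_\la}$, taken over those $[\la]\in[\prin^k]_\sigma$ for which $\Var(J_\la)=\ov{L\cdot f}$.
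\item The vertex algebra $H^0_f(V_k(\g))$ is simple, and so equals $\W_k(\g,f)$.
\end{enumerate}
\end{mainthm}

The theorem applies, for example, to subregular $f$ in types $D$ and $E$ with $q\ge h^\vee$. There the associated variety is a Kleinian singularity, $f$ is not of standard Levi type, and the $\W$-algebra has no fields of weight one.

Part (3) is the admissible case of the conjecture \cite{KRW,KW08} that $H^0_f(V_k(\g))$ is zero or simple; see \cite{SYZ} for a recent use of this conjecture. It was known for minimal $f$ \cite{A05} and, at admissible level, for $f$ with a good even grading \cite[Theorem 7.8]{AvE}.

Without the restriction on the grading, complete reducibility fails, already for $V_k(\mathfrak{sl}_2)$ with $q>1$. Our second result, from which the first is derived, says that the Zhu algebra accounts for all of this failure.

\begin{mainthm}[Theorems \ref{thm:zhuW} and \ref{thm:equiv}]\label{main2}
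Let $k$, $f$ and $\sigma$ be as above. Taking singular vectors is an equivalence from the category of all positive energy $\sigma$-modules of $\W_k(\g,f)$ to the category of all modules over the Zhu algebra
\[
A_\sigma(\W_k(\g,f))\cong\prod_{[\la]\in[\prin^k]_\sigma}\bigl(U(\fl)/J_\la\bigr)_\dagger ,
\]
where $(-)_\dagger$ is finite Hamiltonian reduction. Each of these $\sigma$-modules is the ``$-$''-reduction of a $V_k(\g)$-module.
\end{mainthm}

For $f\in\mbo_q$ this recovers the rationality theorems of \cite{AvE,Mc} without tensor categories (Corollary \ref{cor:rat}). It also realises all irreducible modules by reduction, with no hypothesis on the grading. The equivalence appears to be new even for $f=0$. Equivalences of this kind are closely related to the strong identity condition of \cite{DGK}, a partial form of which is studied for $V_k(\g)$ in \cite{AL}. We do not address modular invariance or fusion rules.

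Let us describe the proofs. A general finite $W$-algebra has no Verma modules, so we record only central characters. We first use Harish-Chandra bimodules to extend Kac--Kazhdan linkage to $\affg$-modules generated by an arbitrary $\fl$-module with admissible central character. Next we apply the ``$-$''-reduction of \cite{FKW,KW08} to Whittaker modules instead of highest weight modules. There the functor is exact for every $f$, and it detects all singular vectors and all graded submodules. This is a positive energy version of the affine Skryabin theorem, which is due to Raskin \cite{R} for principal $f$; see also \cite{DR}. Linkage thus passes to the $\W$-algebra, and dominance of admissible weights rules out extensions.

Several ingredients come from earlier work. The final dominance argument is that of \cite{A15b,AvE}, and the proof of exactness by induced and coinduced modules follows the strategy of \cite{A11}. For $\sigma=1$ the Zhu algebra of $H^0_f(V_k(\g))$ was computed in \cite{AvE}, using \cite{A15b}. We give proofs valid for all $\sigma$, because untwisted modules require $\sigma\ne1$ when $f$ is not even.

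\section{Twisted Modules and Zhu Algebras}\label{sec:tw}

Let $B$ be a vertex superalgebra graded by conformal weights $\D_a\in\frac12\Z$. Let $\sigma$ be a diagonalisable automorphism which preserves weights and has eigenvalues of modulus $1$. For $n\in\R$ let $B^{[n]}$ be the eigenspace of eigenvalue $e^{2\pi in}$. A \emph{$\sigma$-module} is a space $M$ with operators $a_n$, linear in $a\in B^{[n]}$, such that $a_nv=0$ for $n\gg0$, $\mathbf 1_n=\delta_{n,0}$, and
\begin{equation}\label{eq:bor}
\sum_{i\ge0}\binom{m+\D_a-1}{i}(a_{(r+i)}b)_{m+n}
=\sum_{i\ge0}(-1)^i\binom ri\Bigl(a_{m+r-i}b_{n-r+i}-(-1)^{r+|a||b|}b_{n-i}a_{m+i}\Bigr)
\end{equation}
for $a\in B^{[m]}$, $b\in B^{[n]}$ and $r\in\Z$. For $\sigma=e^{2\pi i\D}$ this is the usual notion of module.

We say that $M$ has \emph{positive energy} if it admits a grading $M=\bigoplus_{d\in\R_{\ge0}}M_d$ with $a_nM_d\subset M_{d-n}$. Morphisms need not preserve gradings. A vector is \emph{singular} if all $a_n$ with $n>0$ kill it, and $\Omega(M)$ denotes the space of singular vectors.

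The Zhu algebra $A_\sigma(B)$ is a quotient of $B^\sigma$, and it acts on $\Omega(M)$ by zero modes. The functor $\Omega$ has a left adjoint $\bM_B$. The module $\bM_B(E)$ has positive energy and is generated by its degree zero part, which is $E$ \cite[Section 2]{DSK}. For a $\sigma$-stable graded ideal $N$, the algebra $A_\sigma(B/N)$ is the quotient of $A_\sigma(B)$ by the image of $N^\sigma$.

Let $v$ be singular, $r\le-1$, $0<m\le1$, $a\in B^{[m]}$ and $b\in B^{[-m]}$. Then \eqref{eq:bor} gives
\begin{equation}\label{eq:zero}
(a_{(r)}b)_0v=\delta_{m,1}\delta_{r,-1}\,a_0b_0v-\sum_{i\ge1}\binom{m+\D_a-1}{i}(a_{(r+i)}b)_0v .
\end{equation}

A \emph{generating space} of $B$ is a finite dimensional $\sigma$-stable subspace $X$ which is spanned by homogeneous vectors of positive weight and strongly generates $B$. Let $X_{<0}$, $X_0$, $X_{>0}$ be the spaces of symbols $x_n$, $x\in X^{[n]}$, with $n<0$, $n=0$, $n>0$ respectively. We write $S(-)$ for the supersymmetric algebra. For a monomial $u$ in the symbols, $\sym(u)$ is the supersymmetrised product of the corresponding operators.

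\begin{lemma}\label{lem:pbw}
Let $X$ be a generating space of $B$, and $M$ a $\sigma$-module generated by a subspace $E$.
\begin{enumerate}
\item A vector killed by $X_{>0}$ is singular.
\item $M$ is spanned by the vectors $\sym(u_-)\sym(u_0)\sym(u_+)v$, where $u_-\in S(X_{<0})$, $u_0\in S(X_0)$, $u_+\in S(X_{>0})$ and $v\in E$.
\item Suppose that $E$ is singular and stable under zero modes, and that $S(X_{<0})\otimes E\to M$ is bijective. Let $X'$ be a generating space isomorphic to $X$ as a superspace with $\sigma$-action. Then $S(X'_{<0})\otimes E\to M$ is bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
A homogeneous $b$ of positive weight is a sum of vectors $x_{(r)}c$ with $x\in X$, $r\le-1$ and $\D_x+\D_c\le\D_b$. By \eqref{eq:bor}, a mode of $x_{(r)}c$ is a sum of products of a mode of $x$ and a mode of $c$, together with modes of vectors of weight less than $\D_b$. Choosing $0<m\le1$ in \eqref{eq:bor}, we obtain (1) by induction on $\D_b$.

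Let $G_pM$ be the span of the vectors $x^1_{n_1}\cdots x^s_{n_s}v$ with $x^i\in X$, $v\in E$ and $\sum\D_{x^i}\le p$. The same induction gives $b_nG_pM\subset G_{p+\D_b}M$. In particular the filtration is independent of $X$. The supercommutator of $a_m$ and $b_n$ involves only vectors of weight at most $\D_a+\D_b-1$, so all modes supercommute on $\gr M$. Hence $G_pM$ is spanned by the vectors in (2) of total weight at most $p$. This proves (2).

In (3) we may assume $E\ne0$. We then have $\gr M=S(X_{<0})\otimes E$. Nonnegative modes of vectors of positive weight kill $E\subset\gr M$, so they act by zero on $\gr M$. The induction above now shows that every mode acts on $\gr M$ as a polynomial in $X_{<0}$, and equally as a polynomial in $X'_{<0}$. We obtain a surjection $S(X'_{<0})\to S(X_{<0})$ preserving the total mode index. The two sides have the same finite dimension in each degree, so it is bijective.
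\end{proof}

\begin{rem}\label{rem:right}
If $M$ is graded, the modes act from the right on $\bigoplus_dM_d^*$ by transposition, and \eqref{eq:bor} holds there. The proofs of (2) and (3) do not depend on the order of the factors in \eqref{eq:bor}. They therefore apply to these right modules and their submodules, with positive and negative modes interchanged.
\end{rem}

\section{Admissible Weights and Linkage}\label{sec:link}

From now on we fix a twist $\sigma$. Let $\g=\bigoplus_j\g_j$ be the grading by eigenvalues of $\ad x_0$. Choose a Cartan subalgebra $\h$ of the reductive algebra $\fl=\g^\sigma$ containing $x_0$. It is a Cartan subalgebra of $\g$, and $\sigma=\exp(2\pi i\ad y)$ for some real $y\in\h$. We choose $y$ and the positive roots so that $0\le\al(y)\le1$ for all $\al>0$. No relation between the positive roots and $x_0$ is needed.

Let $\affg=\g[t,t^{-1}]\oplus\C K$ be the affine Lie algebra, and $D=t\,d/dt$. We grade $V^k(\g)$ by giving $\g_j$ weight $1-j$. The formulas
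\[
(e_\al)_{n+\al(y)}=e_\al t^n,\qquad u_n=ut^n+\delta_{n,0}\,k\,(x_0-y,u)\quad(u\in\h)
\]
identify $\sigma$-modules of $V^k(\g)$ with smooth $\affg$-modules of level $k$. This identification is the twist by Li's operator $\D(x_0-y,z)$ \cite{Li}, which is invertible and preserves ideals. So it matches $\sigma$-modules of $V_k(\g)$ with untwisted $V_k(\g)$-modules. The operators $a_0-k(x_0,a)$, $a\in\fl$, define an action of $\fl$, and $A_\sigma(V^k(\g))=U(\fl)$.

The signs of the eigenvalues of $\ad(D+y)$ give a decomposition
\[
\affg=\fu_-\oplus(\fl\oplus\C K)\oplus\fu_+,
\]
whose middle term is the Levi factor of a standard parabolic subalgebra. Let $\Gamma\subset\R_{\ge0}$ be the monoid generated by the positive eigenvalues. Its bounded subsets are finite. A \emph{graded} $\affg$-module will mean a $\Gamma$-graded module of level $k$ on which $a_n$ lowers the degree by $n$. For an $\fl$-module $F$ we have the induced and coinduced graded modules
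\[
M(F)=U(\fu_-)\otimes F,\qquad P(F)=\bigoplus_d\Hom(U(\fu_+)_d,F).
\]
We use the same notation for graded $(\fl\oplus\fu_+)$-modules $F$ in the first case, and graded $(\fl\oplus\fu_-)$-modules $F$ in the second.

For a weight $\la$ of level $k$, let $\wh M(\la)$ and $\wh L(\la)$ be the Verma module and its simple quotient. Their lowest pieces are a Verma module $M_\fl(\la)$ and a simple module $L_\fl(\la)$ over $\fl$. Let $\gamma_\la$ be the character by which the centre $\mathcal Z$ of $U(\fl)$ acts on them, and put
\[
U_\la=U(\fl)/U(\fl)\ker\gamma_\la,\qquad J_\la=\Ann_{U(\fl)}L_\fl(\la).
\]

Let $k$ be admissible. Then $\prin^k$ is the finite set of $\la\in\h^*$ such that $\la+k\Lambda_0$ is regular dominant and its integral root system is conjugate to that of $k\Lambda_0$ under the extended affine Weyl group. Such $\la$ is in particular regular dominant for $\fl$. Hence $J_\la$ is the unique maximal ideal containing $\ker\gamma_\la$ (see \cite{Jan}).

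By a Harish-Chandra bimodule we mean a finitely generated $U(\fl)$-bimodule on which the adjoint action is locally finite and semisimple. We use two classical facts.

\begin{thm}\label{thm:BG}\leavevmode
\begin{enumerate}
\item \textup{(Kostant \cite{Ko})} If an $\fl$-module has a central character, then $\mathcal Z$ acts on its tensor product with a finite dimensional module through a finite dimensional quotient.
\item \textup{(Bernstein--Gelfand \cite[Theorem 5.9]{BG})} If $\nu$ is regular dominant for $\fl$, then the functor $-\otimes_{U(\fl)}M_\fl(\nu)$ is exact and faithful on Harish-Chandra bimodules killed on the right by $\ker\gamma_\nu$.
\end{enumerate}
\end{thm}

Define the \emph{type} of a level $k$ weight $\nu$ of $\h\oplus\C K\oplus\C D$ to be the pair $(-\nu(D+y),\gamma_\nu)$. The Weyl group $W_\fl$ of $\fl$ is a parabolic subgroup of the affine Weyl group and fixes $D+y$. So two weights have the same type exactly when they are conjugate under the dot action of $W_\fl$.

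For $\la\in\prin^k$ let $\wh\la$ be its extension of level $k$ with $\wh\la(D+y)=0$, and let $\wh W(\wh\la)$ be the integral Weyl group. We denote by $\Sigma(\la)$ the set of types of the weights in $\wh W(\wh\la)\circ\wh\la$. Since $\wh\la$ is dominant, these weights are $\le\wh\la$, and their degrees lie in $\Gamma$.

\begin{lemma}\label{lem:dom}
If $\la,\mu\in\prin^k$ and $(d,\gamma_\mu)\in\Sigma(\la)$, then $d=0$.
\end{lemma}

\begin{proof}
There are $\nu\in\wh W(\wh\la)\circ\wh\la$ and $w\in W_\fl$ with $w\circ\nu=\wh\mu-d\delta$. Then $w\wh W(\wh\la)w^{-1}=w\wh W(\nu)w^{-1}=\wh W(\wh\mu)$, so $w\circ\wh\la$ lies in $\wh W(\wh\mu)\circ(\wh\mu-d\delta)$. Dominance of $\wh\mu$ gives $w\circ\wh\la\le\wh\mu-d\delta$. Evaluating on $D+y$, we get $0\le-d$.
\end{proof}

\begin{prop}\label{prop:link}
Let $\la\in\prin^k$. Let $M$ be a graded $\affg$-module generated by $M_0$, and suppose that $\mathcal Z$ acts on $M_0$ by $\gamma_\la$. If $\mathcal Z$ acts by a character $\gamma$ on a nonzero vector of $\Omega(M)_d$, then $(d,\gamma)\in\Sigma(\la)$.
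\end{prop}

\begin{proof}
For a graded module $Y$ consider the complex $\bigwedge^\bullet(\fu_+^*)\otimes Y$, formed with the restricted dual, and its cohomology $H^\bullet(\fu_+,Y)$. The degree $d$ part of the complex is a finite sum of tensor products of finite dimensional $\fl$-modules with pieces $Y_{d'}$, $d'\le d$. For all the modules below, $\mathcal Z$ acts on it through a finite dimensional quotient, by Theorem \ref{thm:BG}(1).

Fix $d_1\in\Gamma$. Call $Y$ \emph{linked} if $(d,\gamma)\in\Sigma(\la)$ whenever $d\le d_1$ and $\gamma$ is an eigencharacter of $\mathcal Z$ on $H^\bullet(\fu_+,Y)_d$. If two terms of a short exact sequence are linked, so is the third. A module which vanishes in degrees $\le d_1$ is linked. As $H^0(\fu_+,M)=\Omega(M)$ and $d_1$ is arbitrary, it suffices to prove that $M$ is linked.

\emph{Step 1: $\wh L(\nu)$ and $\wh M(\nu)$, graded by $-(D+y)$, are linked for $\nu\in\wh W(\wh\la)\circ\wh\la$.} The graded pieces of $\wh M(\nu)$ and $P(L_\fl(\nu))$ have finite length over $\fl$. The second module is contragredient to a quotient of the first. By \cite{KK}, the simple subquotients of both have highest weights in $\wh W(\wh\la)\circ\wh\la$. Now $P(L_\fl(\nu))$ is linked, since its cohomology is $L_\fl(\nu)$. It contains $\wh L(\nu)$, and the quotient lives in higher degrees. Descending induction on the degree of $\nu$ shows that every $\wh L(\nu)$ is linked. Hence so is every $\wh M(\nu)$.

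\emph{Step 2: if $(d_0,\gamma_0)\in\Sigma(\la)$ and $F$ is any $\fl$-module with central character $\gamma_0$, placed in degree $d_0$, then $M(F)$ is linked.} Choose $\nu\in\wh W(\wh\la)\circ\wh\la$ of this type and dominant for $\fl$. It is regular. The degree $d$ part of the complex of $M(U_\nu)$ is a bounded complex of Harish-Chandra bimodules, free as right $U_\nu$-modules. Let $\mathcal K$ be its direct summand on which the left action of $\mathcal Z$ has generalised eigencharacter $\gamma$.

Suppose that $d\le d_1$ and $(d,\gamma)\notin\Sigma(\la)$. By Step 1 the complex $\mathcal K\otimes_{U_\nu}M_\fl(\nu)$ is acyclic, so $\mathcal K$ is acyclic by Theorem \ref{thm:BG}(2). A bounded acyclic complex of projective right modules is contractible. Hence $\mathcal K\otimes_{U_\nu}F$ is acyclic, as required.

\emph{Step 3: for $F$ as in Step 2, every graded quotient $M(F)/R$ is linked.} We use descending induction on $d_0$. Replacing $F$ by a quotient, we may assume $R_{d_0}=0$. Put $R^0=0$, and suppose that $R^i\subset R$ has been constructed with $M(F)/R^i$ linked. Let $d>d_0$ be the lowest degree of $R/R^i$. If $R=R^i$ or $d>d_1$ we are done.

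Otherwise let $F'$ be a nonzero eigenspace of $\mathcal Z$ in $(R/R^i)_d$, and let $R^{i+1}/R^i$ be the submodule it generates. Since $F'$ is singular in $M(F)/R^i$, its type lies in $\Sigma(\la)$. By induction $R^{i+1}/R^i$ is linked, and hence so is $M(F)/R^{i+1}$. The process stops, because $\mathcal Z$ acts on $M(F)_{\le d_1}$ through a finite dimensional algebra.
\end{proof}

\section{Twisted Zhu Algebras of Admissible Affine Vertex Algebras}

Let $k$ be admissible, and write $A_\sigma(V_k(\g))=U(\fl)/I_k$. We need the following results.

\begin{thm}\label{thm:O}\leavevmode
\begin{enumerate}
\item \textup{(Arakawa \cite{A16})} The nonzero highest weight $V_k(\g)$-modules are exactly the simple modules $\wh L(\la)$ with $\la\in\prin^k$.
\item \textup{(Gorelik--Kac \cite{GK})} These modules have no nonsplit self-extensions as $V_k(\g)$-modules.
\end{enumerate}
\end{thm}

For $\sigma=1$ the next statement is \cite[Theorem 3.4]{AvE}, which rests on the same two results.

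\begin{thm}\label{thm:zhuV}
We have $A_\sigma(V_k(\g))\cong\prod_{[\la]\in[\prin^k]_\sigma}U(\fl)/J_\la$.
\end{thm}

\begin{proof}
Put $U=U(\fl)$, $I=I_k$ and $J=\bigcap_\la J_\la$. The $J_\la$ are maximal, so we must show that $I=J$. By Duflo's theorem and Theorem \ref{thm:O}(1), the $J_\la$ are exactly the primitive ideals containing $I$. Since $U$ is a Noetherian Jacobson ring, $J^s\subset I\subset J$ for some $s$.

Fix $\la\in\prin^k$. Let $R$ be the localisation of $S(\h)$ at the highest weight of $M_\fl(\la)$. Let $\mathbb M$ be the Verma module of $\fl$ over $R$, whose highest weight space is $R$. The centre acts on $\mathbb M$ through the Harish-Chandra map $\mathcal Z\to R$. This map is flat, and $\ker\gamma_\la$ generates the maximal ideal of $R$ because $\la$ is regular. Thus $\mathbb M$ is flat over $\mathcal Z$, and $\mathbb M/(\ker\gamma_\la)\mathbb M=M_\fl(\la)$. As $U$ is free over $\mathcal Z$, we get
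\[
\Tor_1^U(U/J_\la,\mathbb M)=\Tor_1^{U_\la}(U/J_\la,M_\fl(\la))=0,
\]
where the vanishing follows from exactness in Theorem \ref{thm:BG}(2). If $J_\mu\ne J_\la$, some element of $\ker\gamma_\mu$ acts invertibly on $\mathbb M$, so $\Tor_1^U(U/J_\mu,\mathbb M)=0$ as well. Therefore the sequence
\begin{equation}\label{eq:tor}
0\to(J/I)\otimes_U\mathbb M\to\mathbb M/I\mathbb M\to\mathbb M/J\mathbb M\to0
\end{equation}
is exact.

We claim that $\mathbb M/I\mathbb M=L_\fl(\la)$. Its highest weight space is a nonzero quotient of $R$. If this space had dimension greater than one, then $\mathbb M/I\mathbb M$ would have a quotient $F$ generated by a two dimensional highest weight space on which $\h$ is not semisimple. The $V_k(\g)$-module $\bM_{V_k(\g)}(F)$ would then be a nonsplit extension of two highest weight modules of highest weight $\la$, contrary to Theorem \ref{thm:O}. So $\mathbb M/I\mathbb M$ is the lowest piece of a highest weight $V_k(\g)$-module, and the claim follows from Theorem \ref{thm:O}(1).

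The first term of \eqref{eq:tor} therefore vanishes, and so does its quotient $(J/I)\otimes_UM_\fl(\la)$. Faithfulness in Theorem \ref{thm:BG}(2) gives $J/I=(J/I)\ker\gamma_\la$. This holds for every $\la\in\prin^k$, and $(\prod_\la\ker\gamma_\la)^s\subset I$. Hence $J=I$.
\end{proof}

\section{The ``$-$''-Reduction of Whittaker Modules}\label{sec:red}

In this section $k\ne-h^\vee$ and $f$ are arbitrary, and $\W^k=\W^k(\g,f)$.

We recall the construction of $\W^k$ from \cite{KRW,KW04}. Put $\chi=(f,-)$. Indices $\al,\beta,\gamma$ run over the roots with $j_\al=\al(x_0)>0$. Let $\mathcal G$ be the free field algebra generated by odd fields $\varphi_\al$ and $\varphi^\al$, of weights $1-j_\al$ and $j_\al$, and by even fields $\Phi_\al$ of weight $\frac12$ for $j_\al=\frac12$. The brackets are
\[
[\varphi_\al{}_\la\varphi^\beta]=\delta_{\al\beta},\qquad[\Phi_\al{}_\la\Phi_\beta]=\chi([e_\al,e_\beta]).
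\]
We set $\Phi_\al=0$ if $j_\al\ne\frac12$, and define $\Phi_u$ for $u\in\g_{>0}$ by linearity. The ghost degrees of $\varphi^\al$ and $\varphi_\al$ are $1$ and $-1$. On $C=V^k(\g)\otimes\mathcal G$ we have the differential $\partial=Q_{(0)}$, where
\[
Q=\sum_\al\bigl(e_\al+\chi(e_\al)+\Phi_\al\bigr)\varphi^\al-\frac12\sum_{\al,\beta,\gamma}c^\gamma_{\al\beta}\,\varphi_\gamma\varphi^\al\varphi^\beta ,
\]
and $\W^k=H^0(C,\partial)$. The twist $\sigma$ acts on $C$, fixing $Q$ and the conformal vector. The twist $\exp(2\pi i\ad x_0)$ acts as $e^{2\pi i\D}$.

Let $J^a$, for $a\in\g$, be the usual sum of the current $a$ and a bilinear expression in the $\varphi_\al,\varphi^\beta$. The following facts are proved in \cite[Sections 2 and 4]{KW04}.
\begin{itemize}
\item We have $\partial\varphi_\al=J^{e_\al}+\chi(e_\al)+\Phi_\al$. The span $X^+$ of the $\varphi_\al$ and the $\partial\varphi_\al$ is closed under brackets.
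\item The span $X^-$ of the $J^a$ ($a\in\g_{\le0}$), the $\Phi_\al$ and the $\varphi^\al$ is closed under brackets up to central terms. It is a generating space of a $\partial$-stable subalgebra $C^-$.
\item Modulo derivatives and normally ordered products, $\partial$ sends $J^a$ ($a\in\g_{\le0}$) and $\Phi_a$ ($a\in\g_{1/2}$) to $\pm\sum_\al([f,a],e_\al)\varphi^\al$.
\item $\W^k$ is the algebra of cocycles of ghost degree zero in $C^-$. It is strongly generated by vectors $W^a$ of weight $1+j$, for $a\in\g^f_{-j}$. Here $W^a-J^a$ is a sum of derivatives and normally ordered products of fields $J^b$ and $\Phi_\al$ of smaller weight.
\end{itemize}
We choose $a\mapsto W^a$ linear and $\sigma$-equivariant, and denote its image by $X^W$. Let $Y$ be the span of the $\Phi_\al$ and the $J^a$ with $a\in[e,\g]\cap\g_{\le0}$. The map $\ad f:\g_{\le1/2}\to\g_{<0}$ is surjective with kernel $\g^f$. Hence
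\begin{equation}\label{eq:X}
X=X^W\oplus Y\oplus\partial Y
\end{equation}
agrees with $X^-$ modulo derivatives and products. It is thus a generating space of $C^-$, isomorphic to $X^-$ as a graded superspace with $\sigma$-action. Both $X$ and $X^+$ are subcomplexes of $C$, with $H^\bullet(X)=X^W$ and $H^\bullet(X^+)=0$.

Next we recall Skryabin's equivalence. Put $\fn=\fl\cap\g_{>0}$. Let $\fm\subset\fn$ be the sum of $\fl_{\ge1}$ and a Lagrangian subspace of $\fl_{1/2}$. An $\fl$-module $F$ is \emph{Whittaker} if the elements $u+\chi(u)$, $u\in\fm$, act locally nilpotently. Their joint kernel is denoted $\Wh(F)$. Whittaker modules are closed under subquotients and under tensor products with finite dimensional modules. The functor $\Wh$ is represented by $\mathcal Y=U(\fl)\otimes_{U(\fm)}\C_{-\chi}$, and $U(\fl,f)=\Wh(\mathcal Y)=\operatorname{End}_\fl(\mathcal Y)^{\mathrm{op}}$.

\begin{thm}[\cite{P02,GG}]\label{thm:skr}
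The functor $\Wh$ is an equivalence from Whittaker modules to $U(\fl,f)$-modules, with inverse $\Sk=\mathcal Y\otimes_{U(\fl,f)}-$. For Whittaker $F$ and $i>0$ we have $H^i(\fm,F\otimes\C_\chi)=0$. For the Kazhdan filtration, in which $\fl_j$ has degree $1-j$, restriction to the Slodowy slice identifies $\gr U(\fl,f)$ with $S(\fl^f)$.
\end{thm}

We now define the reduction functor. The zero modes of the $\Phi_u$, $u\in\fl_{1/2}$, generate a Weyl algebra $\mathcal A$. The zero modes of the ghosts generate the Clifford algebra $Cl$ of $\fn\oplus\fn^*$. Let $\mathcal S$ be the right $\mathcal A$-module $\mathcal A/\sum_{u\in\fm}\Phi_u\mathcal A$. For an $\fl$-module $F$ put
\[
\sT(F)=\Hom_\C(\mathcal S,F)\otimes\textstyle\bigwedge^\bullet\fn^* .
\]
This is a module over $U(\fl)\otimes\mathcal A\otimes Cl$. It is also the Chevalley--Eilenberg complex for the action $u\mapsto u+\chi(u)+\Phi_u$ of $\fn$. Under the action $u\cdot s=-s(\chi(u)+\Phi_u)$ we have $\mathcal S\cong U(\fn)\otimes_{U(\fm)}\C_{-\chi}$. Shapiro's lemma and Theorem \ref{thm:skr} therefore give, for Whittaker $F$,
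\begin{equation}\label{eq:top}
H^i(\sT(F))=0\quad(i\ne0),\qquad H^0(\sT(F))\cong\Wh(F),\quad\psi\mapsto\psi(1).
\end{equation}

Let $\mathcal F$ be the Fock module for the nonzero modes of the generators of $\mathcal G$, with vacuum killed by the positive modes. For a graded $\affg$-module $M$, the space
\[
C(M)=\Bigl(\bigoplus_d\sT(M_d)\Bigr)\otimes\mathcal F
\]
is a $\Gamma$-graded $\sigma$-module of $C$ (cf.\ \cite{KW05}). Its cohomology $H^\bullet_-(M)$ with respect to $Q_0$ is a $\Gamma$-graded $\sigma$-module of $\W^k$. The functor $C(-)$ is exact. The space $C(M)_d$ involves only $M_{\le d}$, and its ghost degrees are bounded in terms of $d$ alone. If $d$ is the lowest degree of $M$, then $C(M)_d$ is the complex $\sT(M_d)$.

In particular $A_\sigma(\W^k)$ acts on $\Wh(F)=H^0_-(M(F))_0$, naturally in $F$. This defines a homomorphism $A_\sigma(\W^k)\to U(\fl,f)$. The two algebras are known to be isomorphic \cite{DSK,Ge}; we check that this particular map is an isomorphism.

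\begin{lemma}\label{lem:zhuuniv}
The map $A_\sigma(\W^k)\to U(\fl,f)$ is bijective.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:pbw}(2), the source is spanned by symmetrised monomials in the $W^a$, $a\in\fl^f$. Let $a\in\fl^f_{-j}$. By \eqref{eq:zero}, $W^a_0$ acts on $H^0(\sT(F))$ as $a$ plus a polynomial in $\fl_{\le0}$ and the $\Phi_u$. This polynomial has total weight at most $1+j$, and each of its letters has weight less than $1+j$. We eliminate the $\Phi_u$ using the cocycle condition $\Phi_u\psi=-u\psi$. It follows that the image of $W^a$ has symbol $a$ plus a polynomial in elements of $\fl^f$ of smaller degree. These symbols freely generate $S(\fl^f)$, so our spanning set maps to a basis.
\end{proof}

\begin{prop}\label{prop:ind}
Let $F$ be a Whittaker $\fl$-module.
\begin{enumerate}
\item $H^i_-(M(F))=0$ for $i\ne0$, and $H^0_-(M(F))\cong\bM_{\W^k}(\Wh(F))$.
\item $H^i_-(P(F))=0$ for $i\ne0$, and every singular vector of $H^0_-(P(F))$ has degree zero.
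\end{enumerate}
\end{prop}

\begin{proof}
(1) Filter $C(M(F))=U(\fu_-)\otimes\sT(F)\otimes\mathcal F$ by the PBW degree in $U(\fu_-)$. On the associated graded space, the negative modes of the $J^a$ ($a\in\g_{\le0}$) and of the $\partial\varphi_\al$ act as multiplication by the corresponding elements of $\fu_-$. The negative modes of $\varphi_\al,\varphi^\al,\Phi_\al$ freely generate $\mathcal F$. Hence the map
\[
S(X^+_{<0})\otimes S(X^-_{<0})\otimes\sT(F)\to C(M(F)),\qquad u\otimes u'\otimes v\mapsto\sym(u)\sym(u')v,
\]
is bijective. Apply Lemma \ref{lem:pbw} to the $C^-$-submodule generated by $\sT(F)$. We find that the same formula gives a bijection
\begin{equation}\label{eq:chain}
S(X^+_{<0})\otimes S(X_{<0})\otimes\sT(F)\to C(M(F)),
\end{equation}
with $X$ as in \eqref{eq:X}.

We have $[Q_0,b_n]=(\partial b)_n$, and symmetrisation commutes with derivations that preserve the space of generators. So \eqref{eq:chain} is an isomorphism of complexes. By the K\"unneth formula and \eqref{eq:top}, the cohomology is $S(X^W_{<0})\otimes\Wh(F)$, in ghost degree zero. Thus the composite
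\[
S(X^W_{<0})\otimes\Wh(F)\to\bM_{\W^k}(\Wh(F))\to H^0_-(M(F))
\]
is bijective. The first arrow is surjective by Lemma \ref{lem:pbw}(2), so both arrows are bijective.

(2) The graded dual of $C(P(F))$ is $\sT(F)^*\otimes U(\fu_+)\otimes\mathcal F^*$, and the graded dual $\mathcal F^*$ is freely generated by the positive modes acting from the right. By Remark \ref{rem:right}, the proof of \eqref{eq:chain} applies to this right module. Transposing, we find that the action of positive modes gives an isomorphism of complexes
\[
C(P(F))_d\cong\Hom\bigl((S(X^+_{>0})\otimes S(X_{>0}))_d,\sT(F)\bigr).
\]
Hence the action of the positive modes of $X^W$ identifies $H^\bullet_-(P(F))_d$ with $\Hom(S(X^W_{>0})_d,\Wh(F))$. For $d>0$ a singular vector corresponds to the zero map.
\end{proof}

Let $\mathcal C$ be the category of graded $\affg$-modules whose graded pieces are Whittaker $\fl$-modules.

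\begin{thm}\label{thm:affskr}
Let $M\in\mathcal C$.
\begin{enumerate}
\item $H^i_-(M)=0$ for $i\neq0$. In particular $H^0_-$ is exact on $\mathcal C$.
\item $\Omega(H^0_-(M))_d\cong\Wh(\Omega(M)_d)$ as $U(\fl,f)$-modules, for every $d$.
\item Every graded submodule of $H^0_-(M)$ equals $H^0_-(M')$ for a graded submodule $M'\subset M$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Fix $d$. The natural maps
\[
M(M_{\le d})\to M\to P(M/M_{>d})
\]
are respectively surjective and injective in degrees $\le d$. The outer modules lie in $\mathcal C$. They have finite filtrations by shifts of the modules of Proposition \ref{prop:ind}, so their cohomology lies in ghost degree zero. Let $M^1$ be the kernel of the first map and $M^2$ the cokernel of the second. Then $H^i_-(M)_d$ embeds in $H^{i+1}_-(M^1)_d$ for $i>0$, and is a quotient of $H^{i-1}_-(M^2)_d$ for $i<0$. We iterate and use the bound on ghost degrees in degree $d$.

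(2) Let $R$ be the kernel of $M\to P(M/M_{\ge d})$. It vanishes in degrees below $d$, and $R_d=\Omega(M)_d$. So $H^0_-(R)_d=\Wh(\Omega(M)_d)$ consists of singular vectors of $H^0_-(M)$. On the other hand, $H^0_-(P(M/M_{\ge d}))$ is filtered by the modules $H^0_-(P(M_{d'}))$, $d'<d$, each shifted by $d'$. By Proposition \ref{prop:ind}(2) it has no nonzero singular vector of degree $d$. By exactness, every singular vector in $H^0_-(M)_d$ lies in $H^0_-(R)_d$.

(3) Let $\mathcal N$ be a graded submodule. As $H^0_-$ is exact and commutes with direct sums, there is a largest graded $M'\subset M$ with $H^0_-(M')\subset\mathcal N$. Passing to $M/M'$, we may assume $M'=0$. Suppose $\mathcal N\ne0$, and let $d$ be its lowest degree. By (2) and Theorem \ref{thm:skr}, we have $\mathcal N_d=\Wh(F)$ for a nonzero $\fl$-submodule $F\subset\Omega(M)_d$. The submodule $M''$ generated by $F$ is a quotient of a shift of $M(F)$. By Proposition \ref{prop:ind}(1), $H^0_-(M'')$ is generated by $\mathcal N_d$, and so lies in $\mathcal N$. This contradicts the maximality of $M'$.
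\end{proof}

\section{Zhu Algebras of Admissible $\W$-Algebras}

Let $N$ be an ideal of $V^k(\g)$, and let $I\subset U(\fl)$ be the image of $N^\sigma$ in the Zhu algebra. The functor $H^0_f$ is exact on the Kazhdan--Lusztig category \cite{A15a}. Hence $H^0_f(V^k(\g)/N)$ is the quotient of $\W^k$ by the classes of the cocycles in $N\otimes\mathcal G$. We first produce enough such cocycles.

Let $Z\subset N$ be the sum of the components of Sugawara weight below some bound. It is a finite dimensional $\sigma$-stable $\g[t]$-module. Let $\mathcal D\subset N\otimes\mathcal G$ be the $C^-$-submodule generated by $Z$. Let $\mathcal D^+$ be the span of the vectors $b_{(r)}c$, where $b\in C^-$ has positive weight, $r\le-1$ and $c\in\mathcal D$.

\begin{lemma}\label{lem:lift}
We have $\mathcal D=Z+\mathcal D^+$, and the weights of $\mathcal D$ are bounded below. For each homogeneous $z\in Z^\sigma$ there is a $\sigma$-fixed cocycle in $z+\mathcal D^+$, of the same weight and of ghost degree zero.
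\end{lemma}

\begin{proof}
The induced module $U(\affg)\otimes_{U(\g[t]\oplus\C K)}Z$ maps to $N$, so it suffices to prove the lemma with this module in place of $N$. The PBW argument of Proposition \ref{prop:ind} then shows that $\mathcal D$ has a basis of ordered monomials in the operators $x_{(r)}$ ($x\in X^-$, $r\le-1$) applied to a basis of $Z$. By the formula for the modes of a normally ordered product, $\mathcal D^+$ is the span of the nonempty monomials. This gives the first sentence, and shows that the weight spaces of $\mathcal D$ are finite dimensional. We have
\begin{equation}\label{eq:dz}
\partial z=\sum_\al\sum_{n\ge0}\varphi^\al_{(-n-1)}(e_\al)_{(n)}z\in\mathcal D^+ ,
\end{equation}
so $\mathcal D$ and $\mathcal D^+$ are subcomplexes. Since $\partial$ preserves weights and commutes with $\sigma$, it remains to show that $H^1(\mathcal D^+)=0$.

Filter $\mathcal D$ by giving $b^1_{(r_1)}\cdots b^s_{(r_s)}z$ the degree $\D_z+\sum\D_{b^i}$. This filtration is $\partial$-stable. On $\gr\mathcal D$ the modes supercommute, and the $b_{(r)}$ with $r\ge0$ act by zero. We change generators from $X^-$ to $X$ as in Lemma \ref{lem:pbw}(3), now counting dimensions in each weight. This gives
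\[
\gr\mathcal D^+=S^{>0}\Bigl(\bigoplus_{r\le-1}X_{(r)}\Bigr)\otimes Z .
\]
Filter this complex further by the weight of the factor in $Z$. The vectors $(e_\al)_{(n)}z$ in \eqref{eq:dz} have smaller weight than $z$, so the associated graded differential is the one induced by $\partial|_X$. Its cohomology is $S^{>0}(\bigoplus_rX^W_{(r)})\otimes Z$, which lies in ghost degree zero. Both filtrations are finite on each weight space, so $H^1(\mathcal D^+)=0$.
\end{proof}

\begin{prop}\label{prop:ideal}
Let $F$ be a Whittaker $\fl$-module. The action of $U(\fl,f)$ on $\Wh(F)$ factors through $A_\sigma(H^0_f(V^k(\g)/N))$ if and only if $IF=0$.
\end{prop}

\begin{proof}
Zero modes of vectors of $N\otimes\mathcal G$ act on $\sT(F)=C(M(F))_0$ through $I\otimes\mathcal A\otimes Cl$. This proves the ``if'' part.

Conversely, suppose that the action factors, and let $v\in H^0(\sT(F))$. Note that $H^0(\sT(F))$ is a subspace of $\sT(F)$, since $\sT(F)$ has no negative ghost degrees. So $c_0v=0$ for every $\sigma$-fixed cocycle $c\in N\otimes\mathcal G$ of ghost degree zero.

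We show by induction on the weight that $c_0v=0$ for all homogeneous $c\in\mathcal D^\sigma$. For $c\in\mathcal D^+$ this follows from \eqref{eq:zero}, because each term on the right applies to $v$ the zero mode of a vector of $\mathcal D^\sigma$ of smaller weight. For $c\in Z^\sigma$ it then follows from Lemma \ref{lem:lift}.

The spaces $Z$ exhaust $N$, so $I$ kills $\Wh(F)$. Since $I$ is a two-sided ideal and $\Wh(F)$ generates $F$, we get $IF=0$.
\end{proof}

For a Harish-Chandra bimodule $B$, let $B_\dagger$ be the zeroth cohomology of $B\otimes\mathcal A\otimes Cl$ under the commutator with the Chevalley--Eilenberg differential. The action on \eqref{eq:top} gives the standard isomorphism $U(\fl)_\dagger\cong U(\fl,f)$ \cite[Appendix]{DSK}. The functor $(-)_\dagger$ is exact and agrees with Losev's functor; see \cite{Lo} and \cite[Section 3]{A15b}.

\begin{thm}\label{thm:zhuW}
We have $A_\sigma(H^0_f(V^k(\g)/N))\cong(U(\fl)/I)_\dagger$. In particular, for admissible $k$,
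\[
A_\sigma(H^0_f(V_k(\g)))\cong\prod_{[\la]\in[\prin^k]_\sigma}(U(\fl)/J_\la)_\dagger .
\]
\end{thm}

\begin{proof}
Write the first Zhu algebra as $U(\fl,f)/\mathcal I$. The first sentence of the preceding proof shows that $\mathcal I\subset I_\dagger$. By Proposition \ref{prop:ideal}, $I$ kills $F=\Sk(U(\fl,f)/\mathcal I)$. So $I_\dagger$ kills $\Wh(F)=U(\fl,f)/\mathcal I$, and $\mathcal I=I_\dagger$. The theorem now follows from exactness of $(-)_\dagger$ and Theorem \ref{thm:zhuV}.
\end{proof}

\section{Complete Reducibility}

In this section $k$ is admissible with denominator $q$, and $f\in\ov\mbo_q$. We put $\W=H^0_f(V_k(\g))$, a nonzero quotient of $\W^k$. We will see in Theorem \ref{thm:cr} that $\W=\W_k(\g,f)$.

\begin{prop}\label{prop:nosing}
Let $\mathcal M$ be an $\R_{\ge0}$-graded $\sigma$-module of $\W$ generated by $\mathcal M_0$. Then $\Omega(\mathcal M)=\mathcal M_0$.
\end{prop}

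\begin{proof}
Let $F=\Sk(\mathcal M_0)$. By Proposition \ref{prop:ideal} and Theorem \ref{thm:zhuV}, $F$ is a finite direct sum of modules each killed by some $J_\la$. Filtering $\mathcal M$ accordingly, we may assume that $J_\la F=0$ for a single $\la\in\prin^k$.

Now $\mathcal M$ is a graded quotient of $\bM_{\W^k}(\mathcal M_0)=H^0_-(M(F))$. By Theorem \ref{thm:affskr} there is a graded quotient $M$ of $M(F)$ with
\[
\mathcal M=H^0_-(M),\qquad\Omega(\mathcal M)_d\cong\Wh(\Omega(M)_d).
\]
Suppose $\Omega(\mathcal M)_d\ne0$. It is an $A_\sigma(\W)$-module, so $I_k$ kills $\Omega(M)_d$ by Proposition \ref{prop:ideal}. By Theorem \ref{thm:zhuV}, $\mathcal Z$ acts on a nonzero summand of $\Omega(M)_d$ by $\gamma_\mu$ for some $\mu\in\prin^k$. Proposition \ref{prop:link} gives $(d,\gamma_\mu)\in\Sigma(\la)$, and Lemma \ref{lem:dom} gives $d=0$.
\end{proof}

\begin{thm}\label{thm:equiv}
The functors $\Omega$ and $\bM_\W$ are mutually inverse equivalences between positive energy $\sigma$-modules of $\W$ and $A_\sigma(\W)$-modules. Moreover $\bM_\W(E)\cong H^0_-(\bM_{V_k(\g)}(\Sk E))$.
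\end{thm}

\begin{proof}
Proposition \ref{prop:nosing} gives $\Omega(\bM_\W(E))=E$. Let $\mathcal M$ be any $\R_{\ge0}$-graded $\sigma$-module. Let $\mathcal M^\flat_d$ be the degree $d$ part of the submodule generated by $\mathcal M_{<d}$. By Lemma \ref{lem:pbw}(2) it is the sum of the spaces $x_{-n}\mathcal M_{d-n}$ with $x\in X^W$ and $n>0$. We claim that
\begin{equation}\label{eq:split}
\mathcal M_d=\Omega(\mathcal M)_d\oplus\mathcal M^\flat_d .
\end{equation}

Let $v\in\mathcal M^\flat_d$ be singular. It lies in a submodule generated by finitely many homogeneous vectors of degree less than $d$. By Lemma \ref{lem:pbw}(2), only finitely many degrees below $d$ occur in this submodule. So the submodule has a finite graded filtration whose quotients are each generated by their lowest piece, of degree less than $d$. Proposition \ref{prop:nosing} now forces $v=0$. Thus the sum in \eqref{eq:split} is direct.

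To see that it is all of $\mathcal M_d$, consider the contragredient $\mathcal M'=\bigoplus_d\mathcal M_d^*$. It is defined by the usual formula \cite[Section 5.2]{FHL}: $a_n$ acts as the transpose of $e^{\pi i\D_a}\sum_j(L_1^ja)_{-n}/j!$. It is a positive energy $\sigma^{-1}$-module, and $\sigma^{-1}$ is again a twist. Let $\xi\in\mathcal M_d^*$ vanish on the right side of \eqref{eq:split}. Since $\xi$ vanishes on $\mathcal M^\flat_d$, it is singular. By Lemma \ref{lem:pbw}(1), $\Omega(\mathcal M)_d$ is the joint kernel of finitely many operators $x_n$ with $0<n\le d$. So $\xi$ lies in the sum of the images of their transposes, which is contained in $(\mathcal M')^\flat_d$. The previous paragraph, applied to $\mathcal M'$, gives $\xi=0$. This proves \eqref{eq:split}.

The positive mode indices of $X^W$ are bounded away from zero. So \eqref{eq:split} shows, by induction on the degree, that $\Omega(\mathcal M)$ generates $\mathcal M$. For the same reason, every nonzero submodule of a positive energy module contains a nonzero singular vector. The map $\bM_\W(\Omega(\mathcal M))\to\mathcal M$ is thus surjective, and it is injective because it is injective on singular vectors. This proves the equivalence.

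Finally, $\Sk E$ is an $A_\sigma(V_k(\g))$-module by Proposition \ref{prop:ideal}, and $\bM_{V_k(\g)}(\Sk E)$ is a graded quotient of $M(\Sk E)$. Its reduction is a $\W$-module generated by its degree zero part $E$, and hence equals $\bM_\W(E)$.
\end{proof}

To pass to finite dimensional modules we need two results on finite $W$-algebras.

\begin{thm}\label{thm:PL}\leavevmode
\begin{enumerate}
\item \textup{(Premet \cite[Theorem 3.1]{P07})} If $E$ is a finite dimensional simple $U(\fl,f)$-module, then $\Var(\Ann\Sk E)=\ov{L\cdot f}$.
\item \textup{(Losev \cite{Lo}; see \cite[Theorem 4.1]{AvE})} If $J\subset U(\fl)$ is primitive and $\Var(J)=\ov{L\cdot f}$, then $(U(\fl)/J)_\dagger$ is a finite dimensional semisimple algebra, and $\Fin_J$ is the set of its simple modules.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:cr}
Every grading restricted $\sigma$-module of $\W$ is completely reducible. The irreducible ones are the finitely many modules
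\[
\bM_\W(E),\qquad E\in\Fin_{J_\la},\quad[\la]\in[\prin^k]_\sigma,\quad\Var(J_\la)=\ov{L\cdot f},
\]
and these are pairwise nonisomorphic. Moreover $\W=\W_k(\g,f)$.
\end{thm}

\begin{proof}
Suppose that the factor $(U(\fl)/J_\la)_\dagger$ of $A_\sigma(\W)$ has a finite dimensional simple module $E$. Then $J_\la$ kills $\Sk E$. Being maximal, it is the annihilator of $\Sk E$. By Theorem \ref{thm:PL}, $\Var(J_\la)=\ov{L\cdot f}$, and the factor is finite dimensional and semisimple. Hence every finite dimensional $A_\sigma(\W)$-module is a direct sum of the simple modules $E$ listed in the statement.

For such $E$, the module $\bM_\W(E)$ is irreducible, because each nonzero submodule meets $\Omega(\bM_\W(E))=E$. It is grading restricted by Lemma \ref{lem:pbw}(2).

Now let $\mathcal M$ be grading restricted. The real parts of the eigenvalues of $L_0$ give it, after a shift, a positive energy grading. The $A_\sigma(\W)$-module $\Omega(\mathcal M)$ is the direct sum of its generalised $L_0$-eigenspaces, which are finite dimensional submodules. So it is a direct sum of modules $E$ as above. By Theorem \ref{thm:equiv}, $\mathcal M$ is the direct sum of the corresponding $\bM_\W(E)$.

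Lastly take $\sigma=\exp(2\pi i\ad x_0)$ and $\mathcal M=\W$. The weight zero space of $\W$ is spanned by the vacuum, so every proper ideal lies in positive weights. Hence $\W$ is not a sum of proper ideals. Being completely reducible, it is simple.
\end{proof}

This completes the proofs of Main Theorems \ref{main1} and \ref{main2}. We close with two consequences. For untwisted modules the first is the rationality theorem of \cite{AvE,Mc}.

\begin{cor}\label{cor:rat}
If $f\in\mbo_q$, then every positive energy $\sigma$-module of $\W_k(\g,f)$ is completely reducible.
\end{cor}

\begin{proof}
Filter $A_\sigma(\W)$ by weight. By \eqref{eq:zero}, the associated graded space is a quotient of the $\sigma$-fixed part of $\W/\W_{(-2)}\W$. This is finite dimensional, since $\W$ is lisse \cite{A15a}. By the preceding proof $A_\sigma(\W)$ is semisimple, and Theorem \ref{thm:equiv} applies.
\end{proof}

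The second consequence is a form of rationality in category $\mathcal O$, valid whether or not $f$ is of standard Levi type. It allows infinite dimensional $L_0$-eigenspaces.

\begin{cor}
Let $f\in\ov\mbo_q$. Let $u\in\fl$ commute with the $\mathfrak{sl}_2$-triple, and suppose that $\ad u$ is diagonalisable with real eigenvalues. Let $J\in\W_k(\g,f)$ be the weight one current attached to $u$. Then the $\sigma$-modules which are grading restricted for $L_0+J_0$ are completely reducible, and only finitely many of them, up to isomorphism, are irreducible.
\end{cor}

\begin{proof}
The operator $J_{(0)}$ acts on the $\W$-algebra as the derivation induced by $u$ \cite{KRW}. Twisting by Li's operator $\D(J,z)$ \cite{Li} identifies $\sigma$-modules with $\sigma'$-modules for the twist $\sigma'=\sigma\exp(-2\pi i\ad u)$. It replaces $L_0$ by $L_0+J_0$ plus a constant. Now apply Theorem \ref{thm:cr} to $\sigma'$.
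\end{proof}

\begin{thebibliography}{AvEL}

\bibitem[AL]{AL} V. Alekseev and J. Liu, \emph{Vector bundles of coinvariants for admissible affine vertex operator algebras}, arXiv:2609.09154.

\bibitem[A05]{A05} T. Arakawa, \emph{Representation theory of superconformal algebras and the Kac--Roan--Wakimoto conjecture}, Duke Math. J. 130 (2005).

\bibitem[A11]{A11} T. Arakawa, \emph{Representation theory of $W$-algebras, II}, Adv. Stud. Pure Math. 61 (2011).

\bibitem[A15a]{A15a} T. Arakawa, \emph{Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of $W$-algebras}, Int. Math. Res. Not. (2015).

\bibitem[A15b]{A15b} T. Arakawa, \emph{Rationality of $W$-algebras: principal nilpotent cases}, Ann. of Math. 182 (2015).

\bibitem[A16]{A16} T. Arakawa, \emph{Rationality of admissible affine vertex algebras in the category $\mathcal O$}, Duke Math. J. 165 (2016).

\bibitem[AvE]{AvE} T. Arakawa and J. van Ekeren, \emph{Rationality and fusion rules of exceptional $W$-algebras}, J. Eur. Math. Soc. 25 (2023), 2763--2813.

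\bibitem[AvEL]{AvEL} T. Arakawa, J. van Ekeren and H. Li, \emph{Modular invariance of characters of quasi-lisse vertex algebras}, arXiv:2605.29921.

\bibitem[BG]{BG} J. Bernstein and S. Gelfand, \emph{Tensor products of finite and infinite dimensional representations of semisimple Lie algebras}, Compositio Math. 41 (1980).

\bibitem[DGK]{DGK} C. Damiolini, A. Gibney and D. Krashen, \emph{Conformal blocks on smoothings via mode transition algebras}, Comm. Math. Phys. (2025).

\bibitem[DSK]{DSK} A. De Sole and V. Kac, \emph{Finite vs affine $W$-algebras}, Jpn. J. Math. 1 (2006).

\bibitem[DR]{DR} G. Dhillon and S. Raskin, \emph{Localization for affine $W$-algebras}, Adv. Math. 413 (2023).

\bibitem[FKR]{FKR} Z. Fehily, K. Kawasetsu and D. Ridout, \emph{Classifying relaxed highest-weight modules for admissible-level Bershadsky--Polyakov algebras}, Comm. Math. Phys. 385 (2021).

\bibitem[FF]{FF} B. Feigin and E. Frenkel, \emph{Quantization of the Drinfeld--Sokolov reduction}, Phys. Lett. B 246 (1990).

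\bibitem[FKW]{FKW} E. Frenkel, V. Kac and M. Wakimoto, \emph{Characters and fusion rules for $W$-algebras via quantized Drinfeld--Sokolov reduction}, Comm. Math. Phys. 147 (1992).

\bibitem[FHL]{FHL} I. Frenkel, Y.-Z. Huang and J. Lepowsky, \emph{On axiomatic approaches to vertex operator algebras and modules}, Mem. Amer. Math. Soc. 104 (1993).

\bibitem[GG]{GG} W. L. Gan and V. Ginzburg, \emph{Quantization of Slodowy slices}, Int. Math. Res. Not. (2002).

\bibitem[Ge]{Ge} N. Genra, \emph{Twisted Zhu algebras}, arXiv:2409.09656.

\bibitem[GK]{GK} M. Gorelik and V. Kac, \emph{On complete reducibility for infinite-dimensional Lie algebras}, Adv. Math. 226 (2011).

\bibitem[Jan]{Jan} J. C. Jantzen, \emph{Einh\"ullende Algebren halbeinfacher Lie-Algebren}, Springer, 1983.

\bibitem[KK]{KK} V. Kac and D. Kazhdan, \emph{Structure of representations with highest weight of infinite-dimensional Lie algebras}, Adv. Math. 34 (1979).

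\bibitem[KRW]{KRW} V. Kac, S.-S. Roan and M. Wakimoto, \emph{Quantum reduction for affine superalgebras}, Comm. Math. Phys. 241 (2003).

\bibitem[KW04]{KW04} V. Kac and M. Wakimoto, \emph{Quantum reduction and representation theory of superconformal algebras}, Adv. Math. 185 (2004).

\bibitem[KW05]{KW05} V. Kac and M. Wakimoto, \emph{Quantum reduction in the twisted case}, Progr. Math. 237 (2005).

\bibitem[KW08]{KW08} V. Kac and M. Wakimoto, \emph{On rationality of $W$-algebras}, Transform. Groups 13 (2008).

\bibitem[Ko]{Ko} B. Kostant, \emph{On the tensor product of a finite and an infinite dimensional representation}, J. Funct. Anal. 20 (1975).

\bibitem[Li]{Li} H.-S. Li, \emph{The physics superselection principle in vertex operator algebra theory}, J. Algebra 196 (1997).

\bibitem[Lo]{Lo} I. Losev, \emph{Finite-dimensional representations of $W$-algebras}, Duke Math. J. 159 (2011).

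\bibitem[Mc]{Mc} R. McRae, \emph{On rationality for $C_2$-cofinite vertex operator algebras}, arXiv:2108.01898.

\bibitem[P02]{P02} A. Premet, \emph{Special transverse slices and their enveloping algebras}, with an appendix by S. Skryabin, Adv. Math. 170 (2002).

\bibitem[P07]{P07} A. Premet, \emph{Enveloping algebras of Slodowy slices and the Joseph ideal}, J. Eur. Math. Soc. 9 (2007).

\bibitem[R]{R} S. Raskin, \emph{$W$-algebras and Whittaker categories}, Selecta Math. 27 (2021).

\bibitem[SYZ]{SYZ} P. Shan, W. Yan and Q. Zhao, \emph{Associated varieties of simple affine vertex algebras at rational levels}, arXiv:2606.08990.

\end{thebibliography}

\end{document}
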